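\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E\,}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\I}{\mathbb I}
\newcommand{\W}{\mathbf W}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}
\newcommand{\bB}{\mathbf B}

\title{\bf On the Exact Rate of Convergence\\ to the Semi-Circular Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mathbf X=(X_{jk})_{j,k=1}^n$ be a real symmetric random matrix whose entries on and above the diagonal are independent and centered, with unit variance off the diagonal and bounded fourth moments. Let $\Delta_n^*$ be the Kolmogorov distance between the empirical spectral distribution of $n^{-1/2}\mathbf X$ and the semi-circular law. We prove that, for all $y\ge0$,
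$$
\Pr\Big\{\Big|\pi n\Delta_n^*-\sqrt2\big(\log n-\tfrac34\log\log n\big)\Big|>y\Big\}\le Ce^{-cy}.
$$
For identically distributed entries, a finite fourth moment is also necessary for this difference to be bounded in probability.
\end{abstract}

\section{Introduction}

Let $X_{jk}$, $1\le j\le k\le n$, be independent real random variables, whose laws may depend on $n$. Put $X_{kj}=X_{jk}$ and $\W=n^{-1/2}(X_{jk})_{j,k=1}^n$. Write $\lambda_1\le\dots\le\lambda_n$ for the eigenvalues of $\W$ and $\mathcal F_n(x)=\frac1n\operatorname{card}\{j:\lambda_j\le x\}$. Let $G$ be the distribution function with density $\frac1{2\pi}\sqrt{(4-x^2)_+}$. We study
$$
\Delta_n^*=\sup_x|\mathcal F_n(x)-G(x)|
$$
under the conditions
\begin{equation}\label{cond}
\E X_{jk}=0,\qquad \E X_{jk}^4\le\mu_4\quad(j\le k),\qquad \E X_{jk}^2=1\quad(j<k).
\end{equation}

For entries with tails $\Pr\{|X_{jk}|>t\}\le A\exp\{-t^\varkappa\}$, the rigidity theorem of Erd\H os, Yau and Yin \cite{EYY} gives $n\Delta_n^*\le(\log n)^{C\log\log n}$ with high probability. G\"otze and Tikhomirov \cite{GT} improved this to
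\begin{equation}\label{GTbound}
\Pr\{n\Delta_n^*>l_{n,\alpha}^{4+4/\varkappa}\log n\}\le Ce^{-cl_{n,\alpha}},\qquad l_{n,\alpha}=\log n\,(\log\log n)^\alpha .
\end{equation}
Cacciapuoti, Maltsev and Schlein \cite{CMS} obtained the rate $n^{-1}\log n$ at a fixed point $x$ for sub-Gaussian entries. For the supremum, G\"otze, Naumov, Tikhomirov and Timushev \cite{GNTT} proved the rate $n^{-1}\log^2n$ with $4+\delta$ moments. G\"otze, Naumov and Tikhomirov \cite{GNT} proved the rate $n^{-1}\log^{12}n$ with four moments, and suggested that the exponent could be lowered to $1$ or even $\frac12$.

The leading constant is known in two situations. Claeys, Fahs, Lambert and Webb \cite{CFLW} found it for the Gaussian Unitary Ensemble (GUE) and other unitarily invariant ensembles. Bourgade, Lopatto and Zeitouni \cite{BLZ} showed, for sub-exponential entries, that the supremum over a compact interval inside $(-2,2)$ is $(\sqrt2/\pi+o(1))n^{-1}\log n$ in probability. A second term $-\frac34\log\log n$ and a bounded remainder are predicted by the conjectures of Fyodorov, Hiary and Keating \cite{FHK}; see \cite{FL} for counting functions. For circular $\beta$-ensembles, boundedness of the remainder was proved by Chhaibi, Madaule and Najnudel \cite{CMN}, and its convergence by Paquette and Zeitouni \cite{PZ}. Augeri and Zeitouni \cite{AZ} obtained the second term for a related quantity, the maximum in the bulk of the logarithmic potential of Gaussian $\beta$-ensembles.

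We determine $\Delta_n^*$ up to $O(n^{-1})$, on the whole line and assuming \eqref{cond} only. Put
$$
\ell_n=\sqrt2\,\big(\log n-\tfrac34\log\log n\big).
$$

\begin{thm}\label{main}
Assume \eqref{cond}. There are positive constants $C$ and $c$, depending on $\mu_4$ only, such that for all $n\ge3$ and $y\ge0$
\begin{equation}\label{mainineq}
\Pr\{|\pi n\Delta_n^*-\ell_n|>y\}\le Ce^{-cy}.
\end{equation}
\end{thm}

\begin{rem}
In particular $\E\Delta_n^*=\ell_n/(\pi n)+O(n^{-1})$, and \eqref{GTbound} holds with $l_{n,\alpha}$ in place of $l_{n,\alpha}^{4+4/\varkappa}\log n$. Since $\max_j|nG(\lambda_j)-j|$ differs from $n\Delta_n^*$ by at most one, \eqref{mainineq} is also a two-sided rigidity estimate for the eigenvalues.
\end{rem}

To our knowledge the theorem is new even for the Gaussian Orthogonal Ensemble (GOE). Its moment condition cannot be weakened.

\begin{thm}\label{nec}
Let all $X_{jk}$, $j\le k$, have the law of a fixed random variable $X$ with $\E X=0$ and $\E X^2=1$. Then $\pi n\Delta_n^*-\ell_n$ is bounded in probability if and only if $\E X^4<\infty$.
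\end{thm}

We do not prove that $\pi n\Delta_n^*-\ell_n$ has a limit law, and we treat real matrices only.

The proof follows the logarithm of the characteristic polynomial along the characteristics of Dyson Brownian motion. This method was developed for local laws in \cite{HL,AH,Bou}, and Cipolloni and Landon \cite{CL} used it to find the leading order of a maximum for non-Hermitian matrices. Our main addition is a conditional local law that reaches windows containing a bounded number of eigenvalues (Lemma \ref{key}). It allows us to run the barrier method of Bramson \cite{Bra}, with the barrier of Roberts \cite{Rob}, at a bounded loss. To pass to general entries we use Lindeberg's replacement method, as in \cite{TV}, together with a sign symmetry that removes the third moments (Lemma \ref{swap}).

Throughout, $n$ is large, $C$ and $c$ are positive constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. By $\Z$ we denote a GOE matrix with off-diagonal variance $1/n$ and diagonal variance $2/n$.

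\section{Bounds for the Kolmogorov distance via logarithmic potentials}

Let $\bH$ be a symmetric matrix with eigenvalues $\lambda_j$, spectral distribution function $\mathcal F$ and $\Delta(\bH)=\sup|\mathcal F-G|$. For $z=u+iv$, $v>0$, put $\bR=(\bH-z)^{-1}$ and $m=\frac1n\Tr\bR$, and let $s(z)$ be the Stieltjes transform of $G$. Define
$$
L_{\bH}(z)=\sum_j\log(z-\lambda_j)-n\int\log(z-x)\,dG(x),\qquad U_{\bH}=\im L_{\bH}.
$$
Then $L'=-n(m-s)$, and $U$ is the Poisson integral of
$$
U(x):=\pi n\,(G(x)-\mathcal F(x)),\qquad x\in\mathbb R .
$$
Define $\gamma_l\in[-2,2]$ by $G(\gamma_l)=l/n$, $0\le l\le n$.

\begin{lem}\label{smooth}
{\rm(a)} $\pi n\Delta\le\max_l|U(\gamma_l)|+\pi$.

{\rm(b)} For $v>0$ we have $(1-2nv)\pi n\Delta-4\le\max_{|l|\le3n}|U(l/n+iv)|\le\pi n\Delta$.

{\rm(c)} If $\im z'\ge0$ and $|z'-z|\le Av$, then
$$
|U(z')-U(z)|\le C_A\,nv\big(|m(z)-s(z)|+\im s(z)\big).
$$
\end{lem}

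\begin{proof}
Part (a) follows from the monotonicity of $\mathcal F$ and $G$.

In (b) the upper bound is clear. Choose $x\in[-\frac52,\frac52]$ with $|U(x)|\ge\pi n\Delta-1$. Since $U(x')\le U(x'')+n(x'-x'')$ for $x'>x''$, one of $\pm U$ is at least $\pi n\Delta-4$ on an interval of length $3/n$ with endpoint $x$. This interval contains a point $l/n$ at distance at least $1/n$ from its ends. The Poisson kernel at $l/n+iv$ gives mass at most $nv$ to the complement of the interval, and the lower bound follows.

For (c), apply $|\arg(1+\zeta)-\im\zeta|\le C|\zeta|^2$ with $\zeta=(z'-z)/(z-x)$, and integrate against $n\,d\mathcal F$ and $n\,dG$. This gives the bound $n|z'-z||m-s|+Cn|z'-z|^2(\im m+\im s)/v$. If $z'$ is an eigenvalue, use right continuity.
\end{proof}

\section{Auxiliary Lemmas}

\subsection{Truncation}
Let $c_0$ be a small absolute constant. We call a symmetric random matrix \emph{admissible} if its entries on and above the diagonal are independent and centered, $\E W_{jk}^2=1/n$ for $j\ne k$, and
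$$
\E W_{jk}^4\le\mu n^{-2},\qquad \E W_{jk}^4\I\{|W_{jk}|>c_0\}\le e^{-\sqrt n},
$$
where $1\le\mu\le\log^3n$.

\begin{lem}\label{trunc}
Let $\E X=0$, $\E X^2\le a^2/2$ and $p=a^{-2}\E X^2\I\{|X|>a\}$. There is a variable $\widetilde X$, with the mean and variance of $X$, such that $|\widetilde X|\le a$, $\Pr\{\widetilde X\ne X\}\le3p$ and
$$
\E\widetilde X^4=(1-2p)\,\E X^4\I\{|X|\le a\}+O(a^4p).
$$
\end{lem}

\begin{proof}
Independently of $X$, keep $X\I\{|X|\le a\}$ with probability $1-2p$, and otherwise replace it by a variable $\xi\in\{0,\pm a\}$. The first two moments are preserved if $\E\xi^2=\E X^2+(1-2p)a^2/2$ and $\E\xi$ has a prescribed value of modulus at most $(1-2p)a/2$. Such a $\xi$ exists, because these values satisfy $a|\E\xi|\le\E\xi^2\le a^2$.
\end{proof}

We shall apply this with $a=c_0\sqrt n/2$. If $\nu$ entries on and above the diagonal are changed, then $n\Delta$ changes by at most $2\nu$, by the rank inequality.

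\subsection{Bounds for the resolvent entries}
A \emph{weight} is a positive function $F$ of a symmetric matrix such that $F(\bH')\le e^\pi F(\bH)$ whenever $\bH$ and $\bH'$ differ only in one row and the corresponding column. Let $\Pr_F$ have density $F(\W)/\E F(\W)$.

\begin{lem}\label{local}
Let $\W$ be admissible and let $F$ be a weight. Consider $z=u+iv$ with $|u|\le3$, $v\le2$, and fix $j,k$. The following hold under $\Pr_F$.

{\rm(a)} With probability at least $1-n^{-20}$, $\Gamma(z):=\max_{a,b}|R_{ab}|\le2$ for all $z$ with $nv\ge\log^5n$.

{\rm(b)} With probability at least $1-n^{-1/2}$, $|W_{jk}|+|R_{jk}-\delta_{jk}s|\le n^{-1/25}$ for all $z$ with $v\ge n^{-3/4}$.

{\rm(c)} For fixed $z$ with $nv=\sqrt{\log n}$, $|R_{jk}|\le2$ with probability at least $1-\log^{-20}n$.
\end{lem}

The proof is in Subsection \ref{prooflocal}. A \emph{neighbour} of a matrix is obtained by replacing at most three entries, and their mirror images, by numbers in $[-c_0,c_0]$. If the event in (a) occurs and all entries are bounded by $c_0$, then every neighbour satisfies
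\begin{equation}\label{neigh}
\Gamma(u+iv)\le4\max\{1,(nv)^{-1}\log^5n\}.
\end{equation}
For $nv\ge\log^5n$ this follows from the resolvent identity. For smaller $v$, use $|\partial_vR_{ab}|\le\Gamma/v$, a consequence of $\sum_b|R_{ab}|^2=\im R_{aa}/v$. Note also that the derivatives of $L_{\bH}(z)$ of order $p\ge1$ in the entries of $\bH$ are bounded by $C_p\Gamma^p$.

\subsection{A replacement lemma}
Let $\W,\W'$ be admissible, with the pairs $(W_{jk},W'_{jk})$, $j\le k$, independent, and put $\delta=\sqrt n\max\|W_{jk}-W'_{jk}\|_{L^4}$. A \emph{hybrid} is a symmetric matrix whose $(j,k)$ entry is one of $\pm W_{jk},\pm W'_{jk}$, chosen by a deterministic rule. Let $\bH^{jk\to x}$ be $\bH$ with its $(j,k)$ and $(k,j)$ entries set to $x$, and let $\partial_{jk}$ be the derivative in this variable.

\begin{lem}\label{swap}
Let $F$ be a smooth weight, invariant under conjugation by diagonal matrices with entries $\pm1$, whose derivatives of order at most $9$ are bounded by $n^{10}F$. Suppose that for every hybrid $\bH$ and all $j,k$
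$$
\E\sup|\partial F(\bH')|\le A\,\E F(\bH),\qquad
\E\sup_{|x|\le c_0}|\partial_{jk}^pF(\bH^{jk\to x})|\le B\,\E F(\bH).
$$
Here the first supremum runs over derivatives $\partial$ of order $9$ and neighbours $\bH'$ of $\bH$, while $p=4$ if $j\ne k$ and $p=2$ if $j=k$. Then
$$
|\log\E F(\W)-\log\E F(\W')|\le C\mu^3(An^{-1/2}+B\delta)+n^{-1}.
$$
\end{lem}

\begin{proof}
Replace the entries one at a time. Let $\bH$ be the current hybrid, normalize $\E F(\bH)=1$, and put $f(x)=\E F(\bH^{jk\to x})$. Since $F$ is a weight, any change in rows $j$ and $k$ leaves $\E F\asymp1$. In the Taylor remainders below, values outside $[-c_0,c_0]$ contribute $O(n^Ce^{-\sqrt n})$ and are omitted.

For $j\ne k$, the remainder of the cubic Taylor polynomial of $f$ has derivative at most $B|x|^3$. By H\"older's inequality, the replacement changes $\E F$ by at most $C\mu(n^{-3/2}|f'''(0)|+B\delta n^{-2})$. For $j=k$, the linear Taylor polynomial gives $C\mu B\delta/n$. It is therefore enough to prove $|f'''(0)|\le C\mu^2A/n$.

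Let $\phi=\partial_{jk}^3F(\bH^{jk\to0})$, and let the operator $\mathsf s_{ab}$ change the sign of the entry $(a,b)$. By the invariance of $F$, each of $\prod_{a\ne j,k}\mathsf s_{ja}$ and $\prod_{b\ne j,k}\mathsf s_{kb}$ changes the sign of $\phi$. Hence
$$
4\phi=\Big(1-\prod_a\mathsf s_{ja}\Big)\Big(1-\prod_b\mathsf s_{kb}\Big)\phi .
$$
Telescoping both products, we write $4\E\phi$ as a sum of at most $n^2$ terms $\E(1-\mathsf s_{ja})(1-\mathsf s_{kb})\phi$, evaluated at hybrids that agree with $\bH$ outside rows and columns $j,k$. Each integrand is odd in $H_{ja}$ and in $H_{kb}$, and these variables are centered. Taylor's formula in both variables bounds the term by $CA\,\E|H_{ja}|^3\,\E|H_{kb}|^3\le C\mu^2An^{-3}$.
\end{proof}

This use of parity is related to the expansions in unmatched indices of Schnelli and Xu \cite{SX}.

\subsection{A ballot estimate}
The next lemma is a form of the classical barrier estimate. It is proved in Subsection \ref{proofballot}.

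\begin{lem}\label{ballot}
Let $M$ be a continuous martingale with $M_0=0$ and $\langle M\rangle\le T$. Let $g\in C^2[0,T]$ satisfy $g(0)=0$, $|g'|\le2$ and $-2(1+T-u)^{-2}\le g''(u)\le0$. For $k\ge1$ and $\vartheta\in\mathbb R$ put
$$
x_t=k+\vartheta\langle M\rangle_t+g(\langle M\rangle_t)-M_t,\qquad
\mathcal M_t=\exp\{\vartheta M_t-\tfrac12\vartheta^2\langle M\rangle_t\}.
$$
Then for any stopping time $\nu$ and any $h,a\ge0$,
$$
\E\big[\mathcal M_\nu e^{-x_\nu};\ x\ge0\text{ on }[0,\nu],\ |\langle M\rangle_\nu-h|\le a\big]\le C_a\,k\,(1+h)^{-3/2}.
$$
\end{lem}

\section{Bounds for the Laplace transform of $U$}

\begin{prop}\label{laplace}
Let $\W$ be admissible with $\mu$ bounded. There are absolute constants $c_1,C_1$ such that, for $|x|\le2$ and $0\le\lambda\le c_1$,
$$
\E e^{\lambda|U_{\W}(x)|}\le C_\mu\exp\{C_1(\lambda^2\log n+\sqrt{\log n})\}.
$$
\end{prop}

\begin{proof}
We use three known facts about Gaussian matrices with off-diagonal variance $1/n$.
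\begin{itemize}
\item The number of GUE eigenvalues in a half-line is distributed as a sum of independent Bernoulli variables \cite{HKPV}.
\item For the GUE of order $n$, $\E U(x)^2\le C\log n$ uniformly in $x\in\mathbb R$ \cite[Section 3]{NV}.
\item The even-numbered points in the union of the spectra of independent GOE matrices of orders $n$ and $n+1$ are distributed as the GUE spectrum of order $n$ \cite{FR}.
\end{itemize}
The third fact and Cauchy interlacing give $(\E e^{\lambda U_{\Z}(x)})^2\le C\,\E e^{2\lambda U_{\rm GUE}(x)}$ for $|\lambda|\le1$. By the first two, this is at most $\exp\{C(\lambda^2\log n+\sqrt{\log n})\}$. Jensen's inequality extends the bound to $U_{\Z}(z)$, $\im z>0$.

Let $nv=\sqrt{\log n}$ and $|u|\le3$. By interlacing, $F=e^{\lambda U(z)}$ is a weight. Apply Lemma \ref{swap} to $\W$ and an independent $\Z$. By \eqref{neigh} we may take $A=\log^Cn$. The derivatives $\partial_{jk}^pF/F$ involve only the $R_{ab}$ with $a,b\in\{j,k\}$. If these are bounded by $2$, they remain bounded by $4$ when the entry $(j,k)$ moves within $[-c_0,c_0]$. By Lemma \ref{local}(c), the opposite case has $\Pr_F$-probability $O(\log^{-20}n)$. In that case \eqref{neigh} bounds $|\partial_{jk}^pF|/F$ by $C\log^{20}n$, except with probability $2n^{-20}$. So we may take $B=C$, and
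$$
\E e^{\lambda U_{\W}(z)}\le C_\mu\,\E e^{\lambda U_{\Z}(z)},\qquad|\lambda|\le1 .
$$
Finally, Lemma \ref{smooth}(c) at $x+2iv$ and the Poisson formula in the half-plane $\im z>v$ give
$$
|U(x)|\le|U(x+2iv)|+Cv|L'(x+2iv)|+Cnv\le C\int_{-3}^3\frac{v\,|U(u+iv)|}{(u-x)^2+v^2}\,du+Cnv .
$$
Here the range $|u|>3$ was bounded using $|U|\le\pi n$. Jensen's inequality completes the proof.
\end{proof}

Taking $\lambda$ small, we find an absolute constant $c_2>0$ with
\begin{equation}\label{edge}
\Pr\{|U_{\W}(x)|>\log n\}\le C_\mu n^{-c_2},\qquad|x|\le2 .
\end{equation}
For the rest of the paper we fix
$$
\varepsilon=\min\{c_2/6,10^{-3}\},\qquad\tau=n^{-\varepsilon},\qquad\bar t=1-\tau,\qquad\rho_0=n^{-1/3+\varepsilon}.
$$

\section{Comparison with Gaussian matrices}

In this section $\W$ is admissible, $|W_{jk}|\le c_0/2$ and $\mu=O(\log^2n)$. Put $\W_\tau=\sqrt{1-\tau}\,\W+\sqrt\tau\,\Z'$, where $\Z'$ is an independent GOE matrix. This matrix is admissible too.

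\begin{prop}\label{short}
For $0\le x\le\log^3n$,
$$
\Pr\{\pi n\Delta(\W)>x+10\}\le\Pr\{\pi n\Delta(\W_\tau)>x\}+n^{-\varepsilon/3},
$$
and the same holds with $\W$ and $\W_\tau$ interchanged.
\end{prop}

\begin{proof}
We smooth the maximum as in \cite{LLM}. With $z_l=l/n+i/(n\log^3n)$, let
$$
\Sigma(\bH)=\frac1{\log n}\log\sum_{|l|\le3n}\big(n^{U(z_l)}+n^{-U(z_l)}\big).
$$
By Lemma \ref{smooth}(b), $(1-2\log^{-3}n)\pi n\Delta-4\le\Sigma\le\pi n\Delta+2$. Let $F=1+\phi(\Sigma-x)$, where $\phi$ is smooth and increases from $0$ to $1$ on $[2,3]$. The derivatives of $F$ of order at most $9$ are bounded by $C(1+\log n\max_l\Gamma(z_l))^9$. By \eqref{neigh}, Lemma \ref{swap} applies with $A=B=\log^Cn$ and $\delta\le\sqrt\tau\log n$.
\end{proof}

At larger distances from the real axis, the law of the entries affects $L$ only through the explicit function
$$
\Xi_{\bH}(z)=\sum_{j<k}\big[\log(1+sH_{jk})+\log(1-sH_{jk})\big]+\sum_j\log(1+sH_{jj})+\frac n2s^2,
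$$
where $s=s(z)$. If all entries are bounded by $c_0$, then
\begin{equation}\label{K}
|\Xi_{\bH}|\le K(\bH):=\Big|\sum_{j<k}H_{jk}^2-\frac n2\Big|+\sum_{j<k}H_{jk}^4+|\Tr\bH|+\sum_jH_{jj}^2 .
\end{equation}

\begin{prop}\label{couple}
Let $z_l=u_l+iv_l$ be at most $n^{1/300}$ points with $|u_l|\le\frac52$ and $n^{-1/2}\le v_l\le1$. There is a coupling of $\W$ and $\Z$ such that, with probability at least $1-2n^{-1/100}$, all entries of $\Z$ are bounded by $c_0$ and
$$
|(L_{\W}-\Xi_{\W})-(L_{\Z}-\Xi_{\Z})|\le1\quad\text{on all the discs }|z-z_l|\le v_l/8 .
$$
\end{prop}

\begin{proof}
Take $q=\lceil\log^2n\rceil$ equally spaced points on each circle $|z-z_l|=v_l/4$. Let $\mathbf y(\bH)\in\mathbb R^d$, $d\le n^{1/200}$, list the real and imaginary parts of $L_{\bH}-\Xi_{\bH}$ at these points. For a Borel set $E\subset\mathbb R^d$, let $E^+$ be its closed $\frac1{10}$-neighbourhood in the maximum norm. Convolution with a product mollifier gives $\phi$ with $\I_E\le\phi\le\I_{E^+}$ whose partial derivatives of order at most $9$ are bounded by $C$. We apply Lemma \ref{swap} to $F=1+\phi(\mathbf y)$. By \eqref{neigh} we may take $A=Cd^9$.

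To find $B$, let $\bR^0$ be the resolvent of $\bH^{jk\to0}$. For $j\ne k$,
$$
L_{\bH^{jk\to x}}-L_{\bH^{jk\to0}}=\log\big((1+xR^0_{jk})^2-x^2R^0_{jj}R^0_{kk}\big),
$$
and for $j=k$ the difference is $\log(1+xR^0_{jj})$. By Lemma \ref{local}(b) and the resolvent identity, $R^0_{ab}=s\delta_{ab}+O(n^{-1/25})$ for $a,b\in\{j,k\}$, with probability $1-O(n^{-1/2})$. The corresponding increment of $L-\Xi$ is then analytic and $O(n^{-1/25})$ in the complex disc $|x|\le\frac12$. Using Cauchy's estimates on this event and \eqref{neigh} off it, we get $B=Cd^4n^{-1/25}$. Therefore
$$
\Pr\{\mathbf y(\W)\in E\}\le\Pr\{\mathbf y(\Z)\in E^+\}+n^{-1/100}\quad\text{for all }E .
$$
By Strassen's theorem \cite{Str}, there is a coupling with $\|\mathbf y(\W)-\mathbf y(\Z)\|_\infty\le\frac1{10}$ outside an event of probability $n^{-1/100}$.

Expand the function in the statement as $\sum_pa_p\zeta^p$, where $\zeta=4(z-z_l)/v_l$. If the entries are bounded by $c_0$, it is bounded by $n^3$ for $|\zeta|\le2$, so $|a_p|\le n^32^{-p}$. The discrete Fourier transform at the $q$ points gives $|a_p+a_{p+q}+\cdots|\le\sqrt2/10$ for $p<q$. Hence $|a_p|\le\frac15$ for all $p$, which gives the claim for $|\zeta|\le\frac12$.
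\end{proof}

\section{Stieltjes transforms along characteristics}\label{flow}

\subsection{The flow}
Let $\bB_t$ be a symmetric matrix Brownian motion in a filtration $(\mathfrak M_t)$, with $\bB_1$ distributed as $\Z$. Let $\mathbf V$ be an $\mathfrak M_{\bar t}$-measurable symmetric matrix. Define
$$
\bH_t=\bB_t\quad(t<\bar t),\qquad\bH_t=\mathbf V+\bB_t-\bB_{\bar t}\quad(t\ge\bar t).
$$
Later $\mathbf V$ will be a multiple of $\W$, coupled to $\bB_{\bar t}$ by Proposition \ref{couple}.

For a complex number $w$ write $\rho=\im w$ and $r=|w|^2$; we always have $\frac12\le r\le2$. The map $z_t(w)=w+t/w$ sends $\{\rho>0,\ r>t\}$ to the upper half-plane. Let $\bR_t=(\bH_t-z_t)^{-1}$, and let $m_t,m_t',m_t''$ be the Stieltjes transform of the spectrum of $\bH_t$ and its $z$-derivatives at $z_t$. All other primes on functions denote derivatives in $w$. Put
$$
L_t(w)=\Tr\log(z_t-\bH_t)-n\log w-\frac{nt}{2w^2}=L_{\bH_t/\sqrt t}\big(z_t/\sqrt t\big),
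$$
$$
D_t=m_t+\frac1w,\qquad P_t=m_t'-\frac1{w^2-t}.
$$
Then $L_0=0$, $L_t'=-nD_tz_t'$ and $D_t'=P_tz_t'$. Away from $t=\bar t$, It\^o's formula gives
\begin{align}
dL_t&=\Tr(\bR_t\,d\bB_t)-\tfrac n2D_t^2\,dt-\tfrac12m_t'\,dt,\label{ito1}\\
dL_t'&=z_t'\Tr(\bR_t^2\,d\bB_t)+P_tL_t'\,dt-\tfrac12m_t''z_t'\,dt.\label{ito2}
\end{align}
For real symmetric $\mathbf A$, the bracket of $\Tr(\mathbf A\,d\bB_t)$ is $\frac2n\Tr\mathbf A^2\,dt$.

The local length scale in $w$ and the effective number of eigenvalues are
$$
d_t=\Big(\frac1\rho+\frac1{r-t}\Big)^{-1},\qquad N_t=n\rho^2(r-t).
$$
From $v_t:=\im z_t=\rho(r-t)/r$ and $|w^2-t|^2=(r-t)^2+4t\rho^2$ we obtain
\begin{equation}\label{geom}
|z_t'|\asymp v_t/d_t,\qquad d_t|L_t'|\asymp N_t|D_t|/\rho .
\end{equation}

Let $\Theta=L_{\bar t}-L_{\bar t-}$ be the jump at time $\bar t$. In this section and the next we assume that, almost surely,
\begin{equation}\label{jump}
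d_{\bar t}|\Theta'|\le\log^4n\quad\text{on }\ \mathbb S'=\{\rho\ge\rho_0/4,\ |r-1|\le\rho/10,\ r\ge1-\tau/2\}.
\end{equation}
We study the field
$$
Y_t(w)=\im\big(L_t(w)-\Theta(w)\I\{t\ge\bar t\}\big).
$$
For $t<r$ it is continuous in $t$, harmonic in $w$ and bounded by $3\pi n$. For $|w|=1$ its boundary value at $t=1$ is given by
\begin{equation}\label{end}
U_{\bH_1}(2\re w)=Y_1(w)+\im\Theta(w).
\end{equation}

\begin{lem}\label{pick}
If $|D_t(w)|\le A\rho$, then $\im m_t\le C\rho$ and $|L_t''|\le CN_t/d_t^2$ within distance $d_t/20$ of $w$. If moreover $|D_t|\le a\rho$, with $a\le A$, on an arc of the circle $\{|w'|=|w|\}$ that contains $w$ and has length at least $d_t/A$, then
$$
|P_t(w)|\le C\sqrt a/(r-t).
$$
The constants depend on $A$ only.
\end{lem}

\begin{proof}
The function $m_t$ maps the disc of radius $d_t/5$ about $w$ into the upper half-plane, and $\im m_t(w)\le C\rho$. By the Schwarz--Pick lemma, $|D_t|\le C\rho$ on the disc of radius $d_t/10$. Cauchy's estimates give the bound for $L_t''$, and also $|D_t''|\le C\rho/d_t^2$. Taylor's formula between $w$ and a point of the arc at distance $c\sqrt a\,d_t$ now yields $|D_t'(w)|\le C\sqrt a\,\rho/d_t$. It remains to use \eqref{geom}.
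\end{proof}

\subsection{The Key Lemma}
Fix $w$ in $\mathbb S=\{\rho\ge\rho_0/2,\ |r-1|\le\rho/100\}$ and put
$$
T=\log(n\rho^3)\asymp\log n,\qquad t^*=\min\{1,1-4(1-r)\},\qquad j^*=\lceil\log N_0\rceil .
$$
For integers $j<j^*$ define $t_j$ by $N_{t_j}=e^j$, and let $t_{j^*}=0$. Define
$$
\mathbb B_t=\{we^{a+ib}:|a|,|b|\le d_t(w)/100\},\qquad Q_t=d_t(w)\sup_{\mathbb B_t}|L_t'| .
$$

\begin{lem}\label{key}
Let $j_0$ be a large enough constant. There are events $\mathcal E_j$, $j_0\le j\le j^*$, with $\mathcal E_{j_0}$ the sure event, such that
\begin{equation}\label{Ej}
\Pr\{\mathcal E_j\mid\mathfrak M_{t_j}\}\le Ce^{-j^6},
\end{equation}
and such that the following holds. Let $J$ be the largest $j$ for which $\mathcal E_j$ occurs. If $J=j\le T/4$, then

{\rm(i)} $Q_t<N_t^{1/4}$ for $t\le\min\{t_j,t^*\}$;

{\rm(ii)} $|Y_t(w)-Y_{t_j}(w)|\le Cj^5$ for $t_j\le t\le t^*$.
\end{lem}

The proof is in Subsection \ref{proofkey}. By \eqref{Ej}, $\Pr\{J>T/4\}\le n^{-20}$.

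Let $\sigma=\sigma(w)$ be the minimum of $t_{j_0}$, $t^*$ and the first time at which $Q_t\ge N_t^{1/4}$. By (i), $\sigma\ge\min\{t_J,t^*\}$ if $J\le T/4$. Put
$$
M_t=\int_0^{t\wedge\sigma}\Tr(\im\bR\,d\bB),\qquad\kappa_t=\min\{T,\log(\rho/d_t)\}.
$$
Before $\sigma$, \eqref{geom} and Lemma \ref{pick} give
$$
n|D_t|^2+|D_t|/v_t+|P_t|\le CN_t^{-3/8}/(r-t),
$$
and the right side has a bounded integral. Moreover $\int_0^r|\im(w^2-t)^{-1}|\,dt\le\pi$ and
$$
\frac{d\langle M\rangle_t}{dt}=\frac{\im m_t}{v_t}-\re m_t'
=\frac{d}{dt}\log\frac{|w^2-t|}{r-t}+\frac{\im D_t}{v_t}-\re P_t .
$$
With \eqref{ito1}, this shows that for $t\le\sigma$
\begin{equation}\label{mart}
|Y_t-M_t|\le C,\qquad|\langle M\rangle_t-\kappa_t|\le C,\qquad d\langle M\rangle_t\le C\,dt/(r-t).
\end{equation}
These constants do not depend on $j_0$. Since $\kappa_\sigma\le T-j_0+1$, we can fix $j_0$ so large that $\langle M\rangle\le T$.

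\section{Large deviations}

\subsection{The upper bound}
For $w\in\mathbb S$ and $0\le u\le T$ define
$$
g(u)=\frac3{2\sqrt2}\log\frac{1+T-u}{1+T},\qquad b(u)=\sqrt2\,u+g(u),
$$
and put $p_h=(1+\min\{h,|T-h|\})^{-3/2}$.

\begin{lem}\label{one}
Fix $a\ge1$, and let $0\le h\le T+a$, $k\ge1$. Let $\mathcal H(w,h,k)$ be the event that for some $t\le t^*$
$$
|\kappa_t-h|\le a,\qquad Y_t\ge b(\kappa_t)+k-a,\qquad Y\le b(\kappa)+k\ \text{ on }[0,t\wedge\sigma].
$$
Then $\Pr\{\mathcal H(w,h,k)\}\le C_a\,k\,e^{-\sqrt2k-h}p_h+n^{-20}$.
\end{lem}

\begin{proof}
We first show that, for a stopping time $\nu\le\sigma$ and $y\ge0$,
\begin{multline}\label{stop}
\Pr\{|\kappa_\nu-h|\le a,\ Y_\nu\ge b(\kappa_\nu)+k-y,\ Y\le b(\kappa)+k\text{ on }[0,\nu]\}\\
\le Ck\,e^{3y-\sqrt2k-h}p_h .
\end{multline}
Use Lemma \ref{ballot} with $\vartheta=\sqrt2$ and with $k+C$ in place of $k$. By \eqref{mart}, on the event in \eqref{stop} we have $x\ge0$ on $[0,\nu]$, $x_\nu\le y+C$ and
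$$
\mathcal M_\nu\ge c\exp\{\sqrt2(k-y)+h+\sqrt2g(h\wedge T)\}.
$$
Since $e^{-\sqrt2g(h\wedge T)}(1+h)^{-3/2}\le Cp_h$, \eqref{stop} follows.

If $\mathcal H$ occurs with $t\le\sigma$, apply \eqref{stop} at the first time that the first two conditions hold. Suppose instead that $t>\sigma$ and $J=j\le T/4$. Then $t_j\le\sigma$ and $\kappa_{t_j}=T-j+O(1)$. Lemma \ref{key}(ii) gives $Y_{t_j}\ge b(\kappa_{t_j})+k-Cj^5$. So $\mathcal E_j$ occurs together with an $\mathfrak M_{t_j}$-measurable event covered by \eqref{stop}, with $T-j$ in place of $h$ and $y=Cj^5$. By \eqref{Ej}, the total probability of these cases is at most
$$
Ck\,e^{-\sqrt2k-T}\sum_je^{Cj^5-j^6}\le Ck\,e^{-\sqrt2k-h}p_h .\qedhere
$$
\end{proof}

Let $\mathbb U=\{|\omega|=1,\ \im\omega\ge\rho_0\}$. Let $\omega_l$ be the point of the upper unit semicircle with $2\re\omega_l=\gamma_l$.

\begin{prop}\label{upper}
For $1\le y\le\log n$,
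$$
\Pr\Big\{\max_{\omega_l\in\mathbb U}|Y_1(\omega_l)|>\ell_n+y\Big\}\le Ce^{-y}.
$$
\end{prop}

\begin{proof}
We treat $Y$; the argument for $-Y$ is identical. For an integer $k\ge1$ let $\mathcal A_k$ be the event that
$$
Y_t(w)\le b(\kappa_t)+\log(1/\rho)+k
$$
whenever $\omega\in\mathbb U$, $N_t\ge1$ and $|w-\omega|\le10^{-3}(1-1/k)d_t$. Here $b,\kappa_t,\rho,N_t,d_t$ are evaluated at $\omega$. Such points $w$ lie in $\mathbb S$ and satisfy $t\le t^*(w)$. They satisfy the same constraints at all earlier times. Evaluating the right side at $w$ instead of $\omega$ changes it by $O(1)$. The event $\mathcal A_k$ always holds for $k\ge10n$.

Suppose that $\mathcal A_{k+1}$ holds and that $\mathcal A_k$ fails at $(\omega,t,w)$. Let $h=\lfloor\kappa_t(\omega)\rfloor$, so that $d_t\asymp\rho e^{-h}$. The function $b(\kappa_t)+\log(1/\rho)+k+1-Y_t(\cdot)$ is harmonic and nonnegative on a disc of radius $ck^{-2}d_t$ about $w$, and is at most $1$ at the center. By Harnack's inequality it is at most $3$ on the disc of half that radius. Hence, for suitable constants $a$ and $C$, the event
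$$
\mathcal H_h(w')=\mathcal H\big(w',h,k+\log(1/\im w')+C\big)
$$
occurs for all $w'$ in a set of area at least $ck^{-4}\rho^2e^{-2h}$. This set lies in
$$
\mathbb S_h=\{w'\in\mathbb S:\ ||w'|-1|\le Ce^{-h}\im w',\ h\le T(w')+a\}.
$$
By Markov's inequality, Lemma \ref{one} and $\sum_hp_h\le C$,
\begin{align*}
\Pr\{\mathcal A_{k+1}\setminus\mathcal A_k\}&\le Ck^4\sum_h\int_{\mathbb S_h}\Pr\{\mathcal H_h(w')\}\frac{e^{2h}\,d^2w'}{(\im w')^2}\\
&\le Ck^5e^{-\sqrt2k}\int_0^\pi(\sin\theta)^{\sqrt2-1}\log\frac e{\sin\theta}\,d\theta+Ck^4n^{-18}.
\end{align*}
Summing up to $10n$ gives $\Pr\{\mathcal A_k^c\}\le Ce^{-k}+n^{-10}$.

If $\mathcal A_k$ holds and $Y_1(\omega_l)>b(T)+\log(1/\rho_l)+k$, where $\rho_l=\im\omega_l$, then $\mathcal H(\omega_l,T,k+\log(1/\rho_l))$ occurs. The probability of the latter event is at most $Ce^{-k}/(n\rho_l^2)+n^{-20}$. We have $\rho_l\asymp(\min\{l,n-l\}/n)^{1/3}$, so $\sum_l1/(n\rho_l^2)\le C$. Finally, $b(T)+\log(1/\rho_l)\le\ell_n+C$, because $T\asymp\log n$.
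\end{proof}

\subsection{The lower bound}
Let $\mathbb J$ consist of $n$ equally spaced points of the arc $\{e^{i\theta}:\pi/12\le\theta\le\pi/6\}$.

\begin{prop}\label{lower}
For $1\le y\le\frac12\log n$,
$$
\Pr\Big\{\max_{\omega\in\mathbb J}Y_1(\omega)<\ell_n-5y-C\Big\}\le Ce^{-y}.
$$
\end{prop}

\begin{proof}
{\it Step 1. Two martingales.} Put $t(u)=1-e^{-y-u}$ for $u\ge0$. For $\omega\in\mathbb J$ let $\widehat M_u=M_{t(u)}-M_{t(0)}$, with bracket $q_u$. By \eqref{mart}, $dq\le C\,du$, and $q_u=u+O(1)$ while $t(u)\le\sigma$. Let $S=\log n-y+C$, with $C$ so large that $q\le S$ and $t(S)\ge\sigma$. Put $\vartheta=(2-3S^{-1}\log S)^{1/2}$. Then
\begin{equation}\label{slope}
\vartheta S=\ell_n-\sqrt2\,y+O(1).
\end{equation}
Let $x_u=1+\vartheta q_u-\widehat M_u$, and stop all processes when $x$ reaches $0$. We call $\omega$ \emph{alive} at $u$ if $t(u)\le\sigma$ and $x>0$ on $[0,u]$. Define
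$$
\mathcal M=e^{\vartheta(1-x)+\vartheta^2q/2},\qquad V=(1+x)\mathcal M,\qquad\Phi=\psi(S+1-q,x)\,\mathcal M,
$$
where $\psi(a,x)=xa^{-3/2}e^{-x^2/2a}$. Since $\psi$ solves the heat equation, $V$ and $\Phi$ are nonnegative martingales. They are bounded by $Cn$, and $\Phi_0\asymp S^{-3/2}$. Writing $d\Phi=\alpha\,d\widehat M$ and $dV=\beta\,d\widehat M$, we have
\begin{equation}\label{coef}
|\alpha|\le C(S+1-q)^{-3/2}V,\qquad|\beta|\le CV .
\end{equation}
Lemma \ref{ballot} with $g=0$ gives
\begin{equation}\label{alive}
\E[\mathcal M_ue^{-x_u};\text{alive}]\le\frac C{(1+u)^{3/2}},\qquad
\E[V_u^2;\text{alive}]\le\frac{Ce^{\vartheta^2u/2}}{(1+u)^{3/2}} .
\end{equation}
The second bound follows from the first, as $(1+x)^2e^{-\vartheta x}\le Ce^{-x}$.

{\it Step 2. The second moment.} Let $\mathcal Z=\frac1n\sum_{\omega\in\mathbb J}\Phi_S(\omega)/\Phi_0$, so that $\E\mathcal Z=1$. Take $\omega,\tilde\omega\in\mathbb J$, and mark quantities at $\tilde\omega$ with a tilde. We have $|z_t-\tilde z_t|\ge c|\omega-\tilde\omega|$, and every eigenvalue is at distance at least $|z_t-\tilde z_t|/2$ from one of these two points. So, while both are alive,
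$$
\frac2n\Tr(\im\bR_t\,\im\tilde\bR_t)\le\frac{8(\tilde v_t\im m_t+v_t\im\tilde m_t)}{|z_t-\tilde z_t|^2}\le\frac{C(1-t)}{|\omega-\tilde\omega|^2}.
$$
Let $h$ be the point of $[0,S]$ nearest to $-\log|\omega-\tilde\omega|-y$, and put $\chi=\min\{1,e^{-2y}|\omega-\tilde\omega|^{-2}\}$. The density in $u$ of the joint bracket of the two martingales $\widehat M$ is at most $C$ for $u\le h$, and at most $C\chi e^{-2(u-h)}$ for $u\ge h$. Use Cauchy--Schwarz and \eqref{alive} up to time $h$, and then \eqref{coef} and Gronwall's lemma. This gives
$$
\E[V_u\tilde V_u;\text{ both alive at }u]\le Ce^{\vartheta^2(u\wedge h)/2}(1+u\wedge h)^{-3/2}.
$$
Integrating $\alpha\tilde\alpha$ against the joint bracket, we obtain
$$
\operatorname{Cov}(\Phi_S,\tilde\Phi_S)\le C\chi\,e^{\vartheta^2h/2}(1+h)^{-3/2}(S+1-h)^{-3}.
$$
For each integer $l\ge0$, the average of $\chi\I\{l\le h<l+1\}$ over all pairs is at most $Ce^{-y-l}$. Hence
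$$
\operatorname{Var}\mathcal Z\le Ce^{-y}\sum_{0\le l\le S}\frac{S^{3-3l/(2S)}}{(1+l)^{3/2}(S+1-l)^3}\le Ce^{-y},
$$
where for $l>S/2$ we used $S^{(S-l)/S}\le S+1-l$. Thus $\mathcal Z\ge\frac12$ with probability at least $1-Ce^{-y}$.

{\it Step 3. Low points contribute little to $\mathcal Z$.} By \eqref{mart}, $\langle M\rangle_{t(0)}\le y+C$, and $\sigma\ge t(0)$ unless $J>T/4$. So
$$
\E[\Phi_S;\,Y_{t(0)}<-2y]=\Phi_0\Pr\{Y_{t(0)}<-2y\}\le Ce^{-y}\Phi_0 .
$$
Next let $\mathcal L=\{Y_1-Y_{t(0)}<\vartheta S-y\}$. Suppose that $J=j\le T/4$ and $\Phi_S>0$. Write $t_j=t(u_j)$, so that $u_j=S-j+O(1)\ge cS$. Then $\omega$ is alive at $u_j$. Lemma \ref{key}(ii) and \eqref{mart} give
$$
x_S=x_{u_j}+O(j^5),\quad\mathcal M_S\le e^{Cj^5}\mathcal M_{u_j},\quad Y_1-Y_{t(0)}\ge\vartheta S-x_{u_j}-Cj^5 .
$$
In particular $x_{u_j}\ge y-Cj^5$ on $\mathcal L$. Also $\psi(a,x)\le e^{5a-2x}$ for $a\ge1$, and $S+1-q_S\le j+C$. Therefore
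$$
\Phi_S\I_{\mathcal L}\le e^{Cj^5-y}\mathcal M_{u_j}e^{-x_{u_j}}.
$$
By \eqref{Ej} and \eqref{alive},
$$
\E[\Phi_S;\mathcal L]\le Ce^{-y}S^{-3/2}\sum_je^{Cj^5-j^6}+Cn^{-19}\le Ce^{-y}\Phi_0 .
$$
So, with probability at least $1-Ce^{-y}$, the points with $Y_1<\vartheta S-3y$ contribute less than $\frac12$ to $\mathcal Z$. Step 2 and \eqref{slope} now give the claim.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Since $\Delta_n^*\le1$, we may assume that $n$ is large. Apply Lemma \ref{trunc} to every entry. The number $\nu$ of changed entries is a sum of independent indicators with $\E\nu\le C$, so $\E e^\nu\le C$. We may therefore assume that $\W$ is admissible, with $\mu$ bounded and $|W_{jk}|\le c_0/2$.

We first construct the flow. Let $\bar z(w)=z_{\bar t}(w)/\sqrt{\bar t}$. On $\mathbb S'$ we have $d_{\bar t}\ge c\min\{\rho,\tau\}$, $cn^{-1/3}\le\im\bar z\le1$ and $|\re\bar z|\le\frac52$. Cover $\mathbb S'$ by $O(\tau^{-2})$ discs with centers $w_l\in\mathbb S'$ and radii $cd_{\bar t}(w_l)$. For small $c$, the map $\bar z$ sends the doubled discs into the discs of Proposition \ref{couple} about the points $\bar z(w_l)$. Couple $\W$ with $\Z=\bB_{\bar t}/\sqrt{\bar t}$ as in that proposition. We include the auxiliary randomness in $\mathfrak M_0$, so that $\W$ is $\mathfrak M_{\bar t}$-measurable.

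Let $\mathcal G$ be the event that the conclusion of Proposition \ref{couple} holds and $K(\W)+K(\Z)\le\log^3n$. Put $\mathbf V=\sqrt{\bar t}\,\W$ on $\mathcal G$ and $\mathbf V=\bB_{\bar t}$ otherwise. Off $\mathcal G$ we have $\Theta=0$. On $\mathcal G$,
\begin{equation}\label{theta}
|\Theta-\Xi_{\W}(\bar z)+\Xi_{\Z}(\bar z)|\le1
\end{equation}
on the doubled discs. So \eqref{jump} follows from \eqref{K} and Cauchy's estimate. On $\mathcal G$, the matrix $\bH_1$ equals $\sqrt{\bar t}\,\W+\bB_1-\bB_{\bar t}$, which we take as $\W_\tau$.

Let $1\le y\le\frac12\log n$. Each sum in \eqref{K} consists of independent terms, which are bounded by $1$ (for $\Z$, outside an event of probability $e^{-cn}$). After the centering shown there, each has bounded mean and variance. By Bernstein's inequality, with probability at least $1-Ce^{-cy}$ the event $\mathcal G$ holds and $|\Theta|\le y$ on $\mathbb S'$. Then \eqref{end} and Propositions \ref{upper} and \ref{lower} give
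$$
\max_{\omega_l\in\mathbb U}|U_{\W_\tau}(\gamma_l)|\le\ell_n+2y,\qquad\pi n\Delta(\W_\tau)\ge\ell_n-6y-C,
$$
with probability at least $1-Ce^{-cy}$. There are $O(n^{3\varepsilon})$ indices $l$ with $\omega_l\notin\mathbb U$. By \eqref{edge}, applied to $\W_\tau$, they all satisfy $|U_{\W_\tau}(\gamma_l)|\le\log n\le\ell_n$ with probability at least $1-Cn^{-c_2/2}$. Lemma \ref{smooth}(a) and Proposition \ref{short} now yield
$$
\Pr\{|\pi n\Delta(\W)-\ell_n|>Cy\}\le Ce^{-cy},\qquad1\le y\le\tfrac12\log n .
$$
After adjusting the constants, this proves \eqref{mainineq} for $y\le C'\log n$ with any fixed $C'$. For larger $y$, Lemma \ref{smooth}(a) and Proposition \ref{laplace} give
$$
\Pr\{\pi n\Delta(\W)>y\}\le Cn^Ce^{-c_1y}\le Ce^{-c_1y/2},
$$
provided that $C'$ is large. \qed

\section{Proof of Theorem \ref{nec}}

Sufficiency is contained in Theorem \ref{main}. Suppose that $\pi n\Delta_n^*-\ell_n$ is bounded in probability and that $\E X^4=\infty$.

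Let $q=\lceil\log n\rceil$, so that $\Pr\{n\Delta_n^*\ge q\}\to0$. We claim that $\Pr\{|X|>4\sqrt n\}<10q/n^2$ for large $n$. Suppose not, and pass to a subsequence on which this fails. Scan the rows $j\le n/2$ in turn. In each row, examine the unused columns $k>n/2$ until an entry with $|W_{jk}|>4$ is found, and mark its column as used. Stop after $q$ successes. This happens with probability tending to one, since otherwise at least $n^2/5$ independent trials give fewer than $q$ successes. In the resulting $2q\times2q$ principal submatrix, all other entries have conditional second moment at most $1/n$. With probability tending to one this submatrix, and hence $\W$, has $q$ eigenvalues larger than $2$. Then $n\Delta_n^*\ge q$, a contradiction.

The claim implies $\mu(a):=\E\min\{X^4,a^2X^2\}=O(\log^2a)$, while $\mu(a)\to\infty$. Also
$$
\mu(a)-\mu(a/2)\ge\tfrac34a^2\,\E X^2\I\{|X|>a\}.
$$
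Put $a=c_0\sqrt n/2$ and $\mu_n=\mu(a)$. Along a subsequence of the powers of $4$ we have $\mu(a/2)/\mu(a)\to1$, and therefore $a^2\E X^2\I\{|X|>a\}=o(\mu_n)$. We work along this subsequence. Lemma \ref{trunc} changes $n\Delta_n^*$ by $o_P(\mu_n)$ and produces entries with fourth moment $(1+o(1))\mu_n$. For the truncated matrix, Chebyshev's inequality gives
$$
\sum_{j<k}W_{jk}^4=(\tfrac12+o_P(1))\mu_n,
$$
and the other terms of $K(\W)$ are $O_P(\sqrt{\mu_n})$.

The construction of Section \ref{proofmain} thus applies, with $\Pr\{\mathcal G\}\to1$. For $\omega=e^{i\theta}\in\mathbb J$ we have $s(\bar z)=-\sqrt{\bar t}/\omega$ and $\sin4\theta\ge\sqrt3/2$. Expanding the logarithms, we get uniformly on $\mathbb J$
$$
\im\Xi_{\W}(\bar z)=\big(\tfrac12\bar t^{\,2}\sin4\theta+O(c_0^2)\big)\sum_{j<k}W_{jk}^4+O_P(\sqrt{\mu_n}).
$$
By \eqref{theta}, $\im\Theta\ge c\mu_n$ on $\mathbb J$ with probability tending to one. Proposition \ref{lower} with $y=\log\mu_n$, together with \eqref{end} and Proposition \ref{short}, gives $\Pr\{\pi n\Delta_n^*\ge\ell_n+c\mu_n/2\}\to1$. As $\mu_n\to\infty$, this is a contradiction. \qed

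\section{Appendix}

\subsection{Proof of the Key Lemma}\label{proofkey}

{\it Step 1. The events.} By \eqref{geom} there is a constant $C_2$ such that $d_t|L_t'|\le N_t$ implies $|D_t|\le C_2\rho$. Fix $j>j_0$. In $\mathbb B_{t_j}$ take a polar grid of mesh at most $e^{-j}d_{t_j}(w)$, with $O(e^{2j})$ points, which includes the corners and the midpoint of the outer arc. In Steps 1 and 2, the symbols $\rho,r,d_t,N_t$ refer to a variable point $w'\in\mathbb B_{t_j}$, unless the argument $w$ is shown.

At each grid point, and until $N_t=1$, consider the martingales
$$
\int_{t_j}^t\I\{|D|\le C_2\rho\}\Tr(\bR\,d\bB),\qquad\int_{t_j}^t\I\{|D|\le C_2\rho\}\,z'\Tr(\bR^2\,d\bB).
$$
Since $\frac1n\Tr|\bR|^2=\im m/v$ and $\|\bR\|\le1/v$, their brackets are at most $Cj$ and $Cj/d_t^2$ respectively. Let $\mathcal E_j$ be the event that, at some grid point and time, the first exceeds $j^4$ or the second exceeds $j^4/d_t$ in modulus. Apply the exponential martingale inequality up to the end of each of the $O(j)$ intervals on which $r-t$ is halved. This gives $\Pr\{\mathcal E_j\mid\mathfrak M_{t_j}\}\le Cje^{2j-cj^7}$, and hence \eqref{Ej}.

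{\it Step 2. Propagation.} Suppose that $\mathcal E_j$ does not occur, and write $Q=Q_{t_j}$. We claim that
\begin{equation}\label{prop}
|L_t'(w')|\le C\Big(\frac Q{d_{t_j}(w)}+\frac{j^4}{d_t}\Big)\qquad\text{if }t\ge t_j\text{ and }N_t\ge C(Q+j^4),
\end{equation}
provided that $t<\bar t$ or $r\ge1-\tau/2$. The constants do not depend on $j_0$.

Consider a full arc of $\mathbb B_{t_j}$ at one of the grid radii. Along it $r$ is constant, and $\rho,d_t,N_t$ vary by bounded factors. Put $x=C_3(Q+j^4)$, with $C_3$ to be chosen. Suppose that $N_t\ge x$ on the arc, and that $d_{t'}|L'_{t'}|\le x$ on the arc for $t_j\le t'<t$. At these times $|D_{t'}|\le C_2\rho$, and also $|D_{t'}|\le C\rho N_t/N_{t'}$. Lemma \ref{pick} and $|m''|\le2\im m/v^2$ give
$$
\int_{t_j}^t|P_{t'}|\,dt'\le C\int_{t_j}^t\frac{(r-t)^{1/2}}{(r-t')^{3/2}}\,dt'\le C,\qquad
\int_{t_j}^t|m''_{t'}z'_{t'}|\,dt'\le\frac{Cj}{d_t},
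$$
with constants independent of $C_3$. If $t_j<\bar t\le t$, then $e^j\ge cn\rho^2\tau$, so $j\ge c\log n$. By \eqref{jump}, the jump of $L'$ is then at most $Cj^4/d_t$.

Now apply Gronwall's lemma to \eqref{ito2}, noting that $1/d_t$ increases with $t$. We obtain the bound in \eqref{prop} at the grid points of the arc at time $t$. The mesh is at most $Cd_t/N_t$, because $d_t/N_t$ increases with $t$. So the bound for $L_t''$ in Lemma \ref{pick} extends the estimate to the whole arc, with an error $C/d_t$. In particular $d_t|L_t'|\le C(Q+j^4)<x$ on the arc, if $C_3$ is large. By right continuity in $t$, the bound $d_t|L'_t|\le x$ persists as long as $N_t\ge x$. Interpolating in the same way from the nearest grid arc of larger radius proves \eqref{prop} for all $w'$.

{\it Step 3. Proof of {\rm(i)}.} Let $J=j\le T/4$. If $\bar t\le t\le t^*$, then $|w|^2\ge1-\tau/4$, and all points of $\mathbb B_t$ satisfy $|w'|^2\ge1-\tau/2$. So the proviso in \eqref{prop} holds on $\mathbb B_t$ for all $t\le t^*$. We show by downward induction on $l$, $j\le l<j^*$, that
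\begin{equation}\label{Ql}
Q_t\le C_4l^4\qquad\text{for }t_{l+1}\le t\le\min\{t_l,t^*\}.
\end{equation}
If $3l>T$, use \eqref{prop} with the index $j^*\le Cl$, for which $Q=0$. If $3l\le T$, use it with the index $2l$. In this case $d_t(w)\le Ce^{-l}d_{t_{2l}}(w)$, so
$$
Q_t\le Ce^{-l}C_4(2l)^4+C(2l)^4 .
$$
This closes the induction if first $C_4$ and then $j_0$ are large. The condition on $N_t$ in \eqref{prop} holds because $N_t\ge ce^l$. For large $j_0$, \eqref{Ql} implies (i).

{\it Step 4. Proof of {\rm(ii)}.} We may assume $t_j\le t^*$. Since $j\le T/4$, we have $r-t_{j+1}\le\min\{\rho,Cn^{-1/3}\}$. Also $1-t\le\frac43(r-t)$ for $t\le t^*$. Hence $t_{j+1}>\bar t$, and after time $t_{j+1}$ the increments of $Y$ are those of $\im L$. By \eqref{Ql}, and \eqref{prop} with the index $j+1$, there is $x=Cj^4$ such that $d_t|L_t'|\le x$ wherever $N_t\ge x$ on the radial segment from $w$ to $w^+$. Here $w^+$ is the midpoint of the outer arc of $\mathbb B_{t_{j+1}}$.

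Let $t_{j+1}\le t\le t^*$. Then $N_t(w^+)\asymp e^j$, which exceeds $Cx$. In \eqref{ito1} at $w^+$, the martingale part is at most $(j+1)^4$ and the integrated drift is at most $C(x^2e^{-j}+1)$. Thus
$$
|L_t(w^+)-L_{t_{j+1}}(w^+)|\le Cj^4 .
$$
Now move from $w^+$ towards $w$ at the fixed time $t$. The part of the segment where $N_t\ge x$ changes $L_t$ by at most $x\int|dw'|/d_t\le Cxj$. If $N_t(w)<x$, let $w''$ be the point of the segment where $N_t=x$. Then $|z_t(w)-z_t(w'')|\le Cv_t(w'')$, and Lemma \ref{smooth}(c) gives
$$
|\im L_t(w)-\im L_t(w'')|\le Cn\,v_t(w'')\big(|D_t(w'')|+\rho\big)\le Cx .
$$
Hence $|\im L_t(w)-\im L_{t_{j+1}}(w^+)|\le Cj^5$ for all such $t$, and (ii) follows. \qed

\subsection{Proof of Lemma \ref{local}}\label{prooflocal}

We use the usual Schur complement argument, and separate the large entries as in \cite{Agg,GNT}. Under $\Pr_F$, the conditional law of a row, or of one entry, given the rest of the matrix has density at most $e^\pi$ with respect to its original law.

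Call an entry \emph{large} if its modulus exceeds $n^{-1/10}$, and a row \emph{clean} if it has no large entry. Given all the other entries, an entry is large with probability at most $C\mu n^{-8/5}$. So a given row is clean with probability $1-O(\mu n^{-3/5})$. Outside an event of probability $n^{-22}$, all entries are bounded by $c_0$, each row has at most $50$ large entries, and the matrix has at most $\sqrt n$ of them.

Write the off-diagonal part of row $j$ as $\xi+\xi'$, where $\xi_k$ is $W_{jk}\I\{|W_{jk}|\le n^{-1/10}\}$ minus its original mean. Then $\|\xi'\|_1+|W_{jj}|\le\epsilon_j$, where $\epsilon_j=2n^{-1/10}$ for clean rows and $\epsilon_j=52c_0$ otherwise. For a fixed vector $a$, a fixed symmetric matrix $\mathbf A$ and $2\le p\le100\log n$,
\begin{align}
\|a\cdot\xi\|_{L^p}&\le Cp\big(n^{-1/10}\max|a_k|+n^{-1/2}\|a\|_2\big),\label{lin}\\
\|\xi^T\mathbf A\xi-n^{-1}\Tr\mathbf A\|_{L^p}&\le Cp^2\big(n^{-1/11}\max|A_{kl}|+n^{-1}\|\mathbf A\|_{\rm HS}\big).\label{quad}
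\end{align}
Bernstein's inequality gives \eqref{lin}. It also gives the diagonal part of \eqref{quad}, since $n\E\xi_k^2=1+O(n^{-1/2})$. For the off-diagonal part, decouple and apply \eqref{lin} twice. The maximum of $n$ linear forms costs a factor $C\log n$, which is absorbed in $n^{-1/11}$.

Let $\bR^{(j)}$ be the resolvent of the minor without row and column $j$. We have $|\Tr\bR-\Tr\bR^{(j)}|\le1/v$, $R^{(j)}_{kl}=R_{kl}-R_{kj}R_{jl}/R_{jj}$, and
$$
R_{jj}^{-1}=W_{jj}-z-(\xi+\xi')^T\bR^{(j)}(\xi+\xi'),\qquad R_{jk}=-R_{jj}\big(\bR^{(j)}(\xi+\xi')\big)_k .
$$
Apply \eqref{lin} and \eqref{quad} conditionally to $\bR^{(j)}$ and its rows, with $p=100\log n$, on a grid of mesh $n^{-10}$ in $\{|u|\le3,\ 1/n\le v\le2\}$. Outside an event of probability $n^{-22}$, the resulting bounds hold throughout this domain, by continuity.

Let $v\ge v_0\ge n^{-1}\log^5n$ and $\Psi=(n^{-1/11}+(nv_0)^{-1/2})\log^2n$. Put $\Lambda=\max_{j,k}|R_{jk}-\delta_{jk}s|$. If $\Lambda\le\frac1{10}$, or if $v=2$, the entries of $\bR$ and $\bR^{(j)}$ are bounded, and we get
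$$
|1+(z+m)R_{jj}|+\max_{k\ne j}|R_{jk}|\le C(\Psi+\epsilon_j).
$$
Averaging over $j$ gives $|(m-s)(m-1/s)|\le C\Psi$. At $v=2$ this forces $|m-s|\le C\Psi$. Now decrease $v$. The distance $|s-1/s|=|z^2-4|^{1/2}$ between the two roots decreases with $v$. While it exceeds a large multiple of $\sqrt\Psi$, continuity keeps $m$ near $s$. Afterwards both roots are within $C\sqrt\Psi$ of $s$. So $|m-s|\le C\sqrt\Psi$ and
$$
\max_k|R_{jk}-\delta_{jk}s|\le C(\sqrt\Psi+\epsilon_j)\le\tfrac1{20},
$$
if $c_0$ is small. By continuity this bound persists down to $v_0$. Taking $v_0=n^{-1}\log^5n$ proves (a), and taking $v_0=n^{-3/4}$ proves (b).

For (c), put $N=\sqrt{\log n}$, fix $u$, and consider the heights $v=(N+l)/n$, $0\le l\le\lceil\log^5n\rceil$. As in \eqref{neigh}, the entries of $\bR$ and $\bR^{(j)}$ are $O(\log^5n)$ there. Call a row \emph{good} at $v$ if it is clean and its quadratic form satisfies the bound in \eqref{quad} with $N^{1/4}$ in place of $Cp^2$. Use Markov's inequality with a large fixed $p$. With probability $1-O(\log^{-21}n)$, at each of these heights the two given rows are good and the proportion of rows that are not good is at most $\log^{-6}n$. We may also assume that $(\bR^{(j)}\xi)_k$ satisfies the bound in \eqref{lin} with $N^{1/4}$ in place of $Cp$, for the given pair $j\ne k$.

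Descend through these heights. While $|m-s|\le\frac15$, each step changes $m$ by $O(1/N)$, and good rows satisfy $|R_{jj}^{-1}+z+m|\le CN^{-1/4}$. The other rows contribute $O(1/\log n)$ to $m$. So $|(m-s)(m-1/s)|\le CN^{-1/4}$, and the same choice of root gives $|m-s|\le CN^{-1/8}$ at all the heights. Hence $|R_{jj}|,|R_{kk}|\le2$. Finally, for $j\ne k$,
$$
|R_{jk}|\le CN^{-1/4}|R_{jj}|\big(1+|R^{(j)}_{kk}|\big)^{1/2}\le CN^{-1/4}(1+|R_{jk}|),
$$
which proves (c). \qed

\subsection{Proof of Lemma \ref{ballot}}\label{proofballot}

We may assume $1\le h-a\le T$; put $u_0=h-a$. Under the measure with density $\mathcal M_\infty$, the process $\vartheta\langle M\rangle-M$ is a martingale. It therefore equals $B(\langle M\rangle)$ for a Brownian motion $B$, possibly on an extended space. Let $\zeta=k+g+B$. On the event in the lemma, $\zeta\ge0$ on $[0,u_0]$ and
$$
x_\nu\ge\zeta(u_0)-4a-\sup_{0\le u\le2a}|B(u_0+u)-B(u_0)|.
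$$
The supremum is independent of the path up to $u_0$, and the density of $\zeta(u_0)$ is at most $u_0^{-1/2}$. So it suffices to prove
$$
\Pr\{\zeta\ge0\text{ on }[0,u_0]\mid\zeta(u_0)=y\}\le Cky/u_0 .
$$
Let $B^\circ$ be a Brownian bridge on $[0,u_0]$, and let $\lambda$ be the linear function from $k$ to $y$. Apply the Cameron--Martin formula to the difference between $g$ and its chord, and integrate by parts. The conditional probability is then at most
$$
\E\Big[\exp\Big\{\int_0^{u_0}|g''|B^\circ\,du\Big\};\ \lambda+B^\circ\ge0\Big].
$$
The event here has probability $1-e^{-2ky/u_0}\le2ky/u_0$. Conditionally on it, $\lambda+B^\circ$ is a three-dimensional Bessel bridge, that is, the modulus of a Brownian bridge in $\mathbb R^3$ from a point of modulus $k$ to a random point of modulus $y$. By the triangle inequality, $B^\circ$ is then dominated by $|\vec B|$, where $\vec B$ is a centered Brownian bridge in $\mathbb R^3$. The coordinates of $\vec B(u)$ have variance at most $u_0-u$, and $\int_0^{u_0}|g''|\sqrt{u_0-u}\,du\le C$. By Jensen's inequality, $\E\exp\{\int|g''||\vec B|\,du\}\le C$. \qed

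\end{document}
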